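\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry,enumerate,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{mainthm}{Theorem \ref{main}}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ep}{Ep}
\DeclareMathOperator{\Aut}{Aut}

\title{The prime and torus decompositions of the underlying spaces of congruence 3-orbifolds, and the orbit spaces of the Bianchi groups}
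\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Let $\Gamma\subset PSL_2(\CC)$ be a congruence arithmetic lattice, cocompact or not, and let $M(\Gamma)$ be the 3-manifold underlying the orbifold $\Gamma\bs\HH^3$. For all but finitely many $\Gamma$ we determine the prime and torus decompositions of $M(\Gamma)$. Both are cut out by totally geodesic surfaces of genus at most one. There is exactly one hyperbolic piece, and its volume is asymptotic to the covolume of $\Gamma$ (Theorem \ref{main}, Corollary \ref{decomp}).
\\[2pt]
Apart from the number of hyperbolic pieces, the same holds for all subgroups of finite index in these lattices. In particular it holds for every arithmetic lattice outside finitely many commensurability classes.
\\[2pt]
For the Bianchi groups, the surfaces come from optimal embeddings of finitely many rational quaternion orders. We count them with Kr\"amer's formulas (Theorem \ref{bianchi}).
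\\[6pt]
\emph{Mathematics subject classification:} 11F06, 11R52, 57K32, 57R18.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\HH$ be hyperbolic 3-space, and let $\Gamma\subset PSL_2(\CC)$ be a lattice of covolume $\vol(\Gamma)$. The orbit space $\Gamma\bs\HH$ is an orientable topological 3-manifold. Its fundamental group is the quotient of $\Gamma$ by the subgroup that the finite subgroups generate. Let $M(\Gamma)$ be the compact manifold obtained by truncating the cusps and capping each boundary sphere with a ball. For a compact orientable 3-manifold $M$ with empty or toral boundary, let $\Vol(M)$ be the sum of the volumes of its hyperbolic pieces.

A \emph{congruence lattice} is a lattice containing the image of a principal congruence subgroup of the norm one group of a quaternion order. Every maximal arithmetic lattice is one. Only finitely many conjugacy classes of arithmetic lattices have covolume below a given bound \cite{Bo}.

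For a plane $P\subset\HH$ let $\Gamma_P$ be its stabilizer. We call $\Gamma_P\bs P$ a \emph{surface of low genus} if it has finite area, $\Gamma$ contains no half-turn about a line in $P$, and filling in its punctures gives a sphere, projective plane, torus or Klein bottle.

If the surfaces of low genus are finite in number, embedded and disjoint, we construct a manifold $M'(\Gamma)$ as follows.
\begin{enumerate}[(a)]
\item Close up the surfaces by disjoint discs in the capping balls of $M(\Gamma)$.
\item As long as one of the surfaces is a disc, Dehn fill the boundary torus that it meets along its boundary, and close up all surfaces meeting this torus by meridian discs. Call the result $\overline M(\Gamma)$.
\item Let $\cF$ be the family of those surfaces which now have Euler characteristic $\ge0$. Cut $\overline M(\Gamma)$ along $\cF$ and cap the boundary spheres.
\end{enumerate}
Step (b) merely replaces connected summands $S^1\times D^2$ by $S^1\times S^2$. Our main result is:

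\begin{mainthm}
For every $\varepsilon>0$ there is a $V$ with the following property. Let $\Gamma$ be a lattice contained in a congruence lattice of covolume $\ge V$. Then:
\begin{enumerate}[(i)]
\item The surfaces of low genus are finite in number, embedded and disjoint.
\item The interior of $M'(\Gamma)$ has a complete hyperbolic metric of finite volume.
\item $(1-\varepsilon)\vol(\Gamma)\le\Vol(M'(\Gamma))=\Vol(M(\Gamma))\le\vol(\Gamma)$.
\item If $\Gamma$ is itself a congruence lattice, then $M'(\Gamma)$ is connected.
\end{enumerate}
\end{mainthm}

\noindent
This determines the prime and torus decompositions of $M(\Gamma)$ (Corollary \ref{decomp}). For example, the only possible prime summands without a hyperbolic piece are $S^1\times S^2$, $S^1\times D^2$ and $\RR P^3$. By (iii), the topology of the orbit space alone determines the covolume up to a factor close to $1$.

\medskip\noindent
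\emph{Remark}: Arithmeticity and large covolume of $\Gamma$ do not suffice. Every closed orientable 3-manifold underlies a cover of one fixed arithmetic orbifold, the Borromean rings with cone angles $\pi/2$ \cite{HLMW}. We do not compute $V$.

\medskip
As an application let $k=\QQ(i\sqrt d)$, with ring of integers $\fo$ and discriminant $D$, and let $t$ be the number of primes dividing $D$. Theorem \ref{bianchi} gives, for large $d$,
\[
M(PSL_2(\fo))\cong N\ \#\ c\,(S^1\times D^2)\ \#\ (a-c)(S^1\times S^2),\qquad c\ge1,\quad 2^{t-1}\le a\ll2^t .
\]
Here $N$ is irreducible and has exactly one hyperbolic piece, of volume $(1+o(1))|D|^{3/2}\zeta_k(2)/4\pi^2$. In contrast, for all but a bounded number of the $2^{t-1}$ types of maximal orders in $M_2(k)$, the orbit space of the norm one group is homeomorphic to a hyperbolic manifold.

The proof has three steps. First, in a congruence lattice of large covolume, the elements that move a point a bounded distance generate an elementary group or preserve a plane (Section \ref{short}). Second, it follows that the rotation axes, together with suitable lines, planes and horoballs, form a set whose components are contractible, uniformly quasiconvex and far apart (Sections \ref{incid} and \ref{skel}). Third, we give the manifold underlying a neighbourhood of this set a smooth hyperbolic structure with the same conformal boundary, and glue it back (Sections \ref{glue} and \ref{dec}).

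Kr\"amer \cite{Kr} classified and counted the non-cyclic finite subgroups of the Bianchi groups and studied their intersections, which describes the singular locus. Hatcher \cite{Ha} computed the surrounding manifolds for small discriminants, and Rahm \cite{Ra} found large torsion in their homology. Frohman and Fine \cite{FF} split the Bianchi groups over $PSL_2(\ZZ)$. Futer and Shalen \cite{FS} treat underlying spaces at very small volume. Belolipetsky's preprint \cite{Be} states that only finitely many maximal cocompact arithmetic lattices have a spherical underlying manifold; this follows from (iii), and we do not use it. In dimension two the counterpart of (iii) is the growth of the genus with the area, see \cite{Zo,LMR,FR}. The surfaces of low genus play a role like that of the modular curves of small degree on Hilbert modular surfaces \cite{HZ}.

The first step rests on the arithmetic Margulis lemma \cite{FHR} and resembles its use for reflection groups in \cite{FH}. The second is a combination argument in the spirit of \cite{BC}. The third is a relative of the Gromov--Thurston $2\pi$ theorem. Gluing along Epstein surfaces appears in Kent and Minsky \cite{KM}; we need constants that are independent of the topology.

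\section{Notation and basics}\label{basics}

Lines and planes are complete and totally geodesic, and horoballs are closed. For a discrete group $\Gamma$, a point $x\in\HH$ and $r>0$ let
\[
\Gamma(x,r):=\langle\gamma\in\Gamma\mid\dist(x,\gamma x)\le r\rangle .
\]
Then $\Gamma(y,r)\subset\Gamma(x,r+2\dist(x,y))$. By the Margulis lemma we can fix $\mu\in(0,1)$ so that $\Gamma(x,3\mu)$ is always elementary.

An elementary discrete group is of one of three kinds. It is finite and fixes a point; or it contains a parabolic element and fixes its fixed point; or it is infinite and preserves a line $m$. In the last case every element $\ne1$ has axis $m$ or is a half-turn about a line meeting $m$ perpendicularly. A non-elementary discrete group preserves at most one plane. If it preserves none, it is Zariski dense in $PSL_2(\CC)$ as a real group. If $\gamma\ne1$ preserves a plane $P$, then $\gamma$ is parabolic with fixed point on $\partial P$, or its axis lies in $P$, or it is a rotation about a line perpendicular to $P$.

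For arithmetic lattices we refer to \cite{MR}. To such a lattice $\Gamma$ belong a field $k\subset\CC$ with exactly one complex place and a $k$-quaternion algebra ramified at all real places. The proper subfields of $k$ are totally real. The squares in $\Gamma$ lift to an order of this algebra. So the traces of their products are integers of $k$, and lie in $[-2,2]$ at the real places. For the prime decomposition and geometrization we refer to \cite{AFW}. We also use the following results.

\begin{enumerate}[(F1)]
\item \cite{FHR} There is an $\varepsilon_0>0$ such that $\Gamma(x,\varepsilon_0[k:\QQ])$ is virtually nilpotent for every arithmetic lattice $\Gamma$ and every $x$.
\item \cite{No,We} Let $G$ be a simply connected semisimple $\QQ$-group. The closure of a finitely generated Zariski dense subgroup of $G(\ZZ)$ in the congruence topology has finite index in $G(\ZZ)$.
\item \cite[Section 2]{ABB} A conjugation invariant random closed subgroup of $PSL_2(\CC)$ is almost surely trivial or Zariski dense in the real group.
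\item The Laplace spectrum orthogonal to the constants is $\ge3/4$ for congruence lattices in $PSL_2(\CC)$, and $\ge3/16$ for those in $PSL_2(\RR)$ (Selberg, Jacquet--Langlands, Gelbart--Jacquet; see \cite{BS}). By Zograf's inequality \cite{Zo} the latter have coarea $\le\frac{128}3\pi(g+1)$, where $g$ is the genus. So by \cite{Bo} those of genus $\le1$ form finitely many conjugacy classes.
\item Let $W$ be a compact connected orientable aspherical 3-manifold with $\partial W\ne\emptyset$, and let $T$ be a union of boundary tori. Call $(W,T)$ \emph{admissible} if these tori are $\pi_1$-injective, their groups form a malnormal family, and every subgroup $\ZZ^2\subset\pi_1W$ is conjugate into one of them. In this case every conformal structure on $\partial W\smallsetminus T$ is the conformal boundary of a geometrically finite hyperbolic structure on the interior of $W$, whose cusps are exactly the tori of $T$ (Thurston, Ahlfors--Bers; see \cite[Chapter 7]{CM}). Irreducibility of $W$ follows from the Poincar\'e conjecture. Elementary structures are allowed.
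\item \cite{BCS} If a finite volume hyperbolic 3-manifold carries a second complete metric of finite volume, with curvature bounded and $\le-1$, then the volume of the second metric is at most the hyperbolic volume.
\item $\Vol(M(\Gamma))\le\vol(\Gamma)$ for every lattice $\Gamma$. Indeed, $\Vol$ is a fixed multiple of the simplicial volume (Gromov, Thurston, Soma \cite{So}), and a torsion-free subgroup of index $n$ gives a map of degree $n$ from a hyperbolic manifold of volume $n\vol(\Gamma)$ to $\Gamma\bs\HH$.
\end{enumerate}

\noindent
The next lemma is a simple case of the escape principle of \cite{EMO}.

\begin{lemma}\label{escape}
Let $S=S^{-1}\subset SL_2(\CC)$ contain $1$. Let $f$ be a polynomial of degree $\le n$ in the real and imaginary parts of the matrix entries. If $f$ does not vanish on $\langle S\rangle$, then it does not vanish on $S^N$, where $N$ depends only on $n$.
\end{lemma}

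\begin{proof}
Let $V_j$ be the space of such polynomials vanishing on $S^j$. Then $V_{j+1}$ consists of the polynomials all of whose translates by $S$ lie in $V_j$. So the decreasing sequence $V_j$ is constant from its first repetition on, and $N=\dim V_0$ suffices.
\end{proof}

\section{Subgroups generated by elements of bounded displacement}\label{short}

\begin{theorem}\label{list}
Let $r>0$. There is a finite set $\mathcal L(r)$ of discrete groups with the following property. Let $\Gamma$ be a congruence lattice, and let $L=\Gamma(x,r)$ be non-elementary. Then $\Gamma$ contains a conjugate $\Lambda$ of a member of $\mathcal L(r)$ such that:
\begin{enumerate}[(i)]
\item If $L$ preserves no plane, then $\Lambda$ is a lattice in $PSL_2(\CC)$.
\item If $L$ preserves a plane $P$, then $\Lambda$ is a congruence Fuchsian lattice acting on $P$.
\end{enumerate}
\end{theorem}

\begin{proof}
Here ``bounded'' means bounded in terms of $r$. We lift to $SL_2(\CC)$. By (F1), $[k:\QQ]$ is bounded.

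We first choose $g\in L$ of bounded word length and put $a=g^2$. In case (i), Lemma \ref{escape} applied to $\operatorname{Im}\tr g^4$ gives $\tr^2a\notin\RR$. In case (ii) all squares in $L$ have real trace. The traces of those that are not hyperbolic are algebraic integers of bounded degree with all conjugates in $[-2,2]$, so they lie in a finite set depending only on $r$. Lemma \ref{escape} then gives a hyperbolic $a$.

As $L$ is non-elementary, some conjugate $b=hah^{-1}$ with $h\in L$ has no fixed point in common with $a$, that is, $\tr[a,b]\ne2$. By Lemma \ref{escape} we can take $h$ of bounded word length. Now $\tr a=\tr b$ and $\tr ab$ are algebraic integers of bounded degree. They are bounded at the real places, and also at the complex place because $a$ and $b$ move $x$ a bounded distance. So there are finitely many possibilities for these traces, and hence for the conjugacy class of the irreducible pair $(a,b)$.

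Let $k_0=\QQ(\tr a,\tr ab)$, with integers $\fo_0$. Then $\fG=\fo_0[a,b]$ is an order in the quaternion algebra $k_0[a,b]$. In case (i) we have $k_0=\QQ(\tr^2a)=k$, and the norm one group $\fG^1$ is a lattice in $SL_2(\CC)$. In case (ii) $k_0$ is real, and each embedding $\sigma\ne\mathrm{id}$ of $k_0$ extends to a real embedding of $k$. So $k_0[a,b]$ ramifies at $\sigma$, and $\fG^1$ is an arithmetic Fuchsian lattice acting on $P$. Moreover $\sigma(\tr^2a)\le4<\tr^2a$, so again $k_0=\QQ(\tr^2a)$.

At each embedding of $k_0$, the group $\langle a,b\rangle$ is Zariski dense in the complex group $SL_2$. No two of the adjoint representations are conjugate, since $\tr^2a$ distinguishes them. By Goursat's lemma $\langle a,b\rangle$ is Zariski dense in the restriction of scalars to $\QQ$. By (F2) its congruence closure has finite index in $\fG^1$. Let $\Lambda$ be the image of this closure in $PSL_2(\CC)$. It depends only on $(a,b)$. It lies in $\Gamma$, because $\Gamma$ contains the images of $a$, of $b$ and of a principal congruence subgroup of $\fG^1$.
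\end{proof}

\begin{corollary}\label{lowgenus}
There is an $R_0$ with the following property. Let $\Gamma$ be a lattice in a congruence lattice $\Gamma_0$, and let $\Gamma_P\bs P$ be a surface of low genus. Then $(\Gamma_0)_P(y,R_0)$ is non-elementary for some $y\in P$.
\end{corollary}

\begin{proof}
The subgroup of $\Gamma_P$ preserving the orientation of $P$ has genus $\le1$. Hence so has the corresponding subgroup of $(\Gamma_0)_P$. The latter is a congruence Fuchsian lattice, by the last two paragraphs of the preceding proof. By (F4) it lies in one of finitely many conjugacy classes.
\end{proof}

\noindent
The next statement is due to Fr\k{a}czyk and Raimbault \cite{FR}. Since conventions for congruence lattices vary, we deduce it from Theorem \ref{list}, using (F3) as they do.

\begin{corollary}\label{thin}
Let $r>0$, and let $\Gamma_n$ be congruence lattices with $\vol(\Gamma_n)\to\infty$. Then the proportion of $\Gamma_n\bs\HH$ on which $\Gamma_n(x,r)\ne1$ tends to $0$.
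\end{corollary}

\begin{proof}
The assertion means that the random conjugates of $\Gamma_n$ converge in law to the trivial group \cite{ABB}. Every limit law is supported on Chabauty limits $L$ of conjugates of the $\Gamma_n$. Any finitely many elements of $L$ are limits of elements of conjugates of groups $\Gamma_n(x_n,r')$, with $r'$ fixed. By Theorem \ref{list}(i) these groups are eventually elementary or preserve a plane. So they preserve a proper non-zero real subspace of $\mathfrak{sl}_2(\CC)$. By compactness of the Grassmannians, so does $L$. Now apply (F3).
\end{proof}

\section{Incidences of lines, planes and horoballs}\label{incid}

Let $R\ge1$. For a Fuchsian lattice $\Lambda\in\mathcal L(6R)$, consider the points $y$ of its plane that no parabolic element of $\Lambda$ moves by less than $\mu$. They form a $\Lambda$-cocompact set. So there is an $R'\ge6R$, depending only on $R$, such that $\Lambda(y,R')$ is non-elementary for all these $\Lambda$ and $y$.

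In this section and the next, let $\Gamma_0$ be a congruence lattice such that
\begin{equation}\label{good}
\text{every $\Gamma_0(x,6R')$ is elementary or preserves a plane.}
\end{equation}
By Theorem \ref{list}(i) this holds if $\vol(\Gamma_0)$ is large in terms of $R$. By \eqref{good}, if a non-elementary subgroup of $\Gamma_0(x,6R')$ preserves a plane, then the whole group preserves that plane.

\begin{definition}\label{pieces} ${}$
\begin{enumerate}[(i)]
\item For a parabolic fixed point $\xi$ of $\Gamma_0$, the \emph{cusp horoball} $B(\xi)$ is the set of points moved at most $\mu$ by a parabolic element of $\Gamma_0$ fixing $\xi$. A point is \emph{thick} if it lies in the interior of no cusp horoball.
\item A \emph{short line} is the axis $\ell$ of an elliptic or loxodromic element of $\Gamma_0$ of translation length $\le4R$. Its \emph{tube} consists of $\ell$ and of the points moved at most $\mu$ by some $\gamma\in\Gamma_0$ with axis $\ell$ and $\gamma^2\ne1$.
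\item A \emph{small plane} is a plane preserved by a non-elementary group $\Gamma_0(x,6R)$.
\item The \emph{cells} are the cusp horoballs, the small planes, and the short lines that lie in no small plane. For a cell $P$, let $P^+$ be the union of $P$ and the tubes of the short lines contained in $P$.
\end{enumerate}
\end{definition}

\noindent
The cusp horoballs are disjoint, and remain so when enlarged by distance $1$. A tube is a metric neighbourhood of its line, possibly of radius $0$. By Theorem \ref{list}(ii) the stabilizer of a small plane $P$ has finite coarea, and every $y\in P$ satisfies at least one of:
\begin{enumerate}[({A}1)]
\item $y$ is in the interior of a cusp horoball $B(\xi)$ with $\xi\in\partial P$;
\item $\Gamma_0(y,R')$ is non-elementary and preserves $P$.
\end{enumerate}

\begin{lemma}\label{near}
Let $P$ be a small plane, $y\in P$ and $\dist(x,y)\le R$. If $\Gamma_0(x,2R')$ is elementary, then $y$ satisfies (A1). Otherwise $\Gamma_0(x,2R')$ preserves $P$.
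\end{lemma}

\begin{proof}
The first assertion follows from $\Gamma_0(y,R')\subset\Gamma_0(x,2R')$. For the second it suffices, by \eqref{good}, to find $y'\in P$ with (A2) and $\dist(x,y')\le2R'$. We may assume that $y$ satisfies (A1). Some generator of $\Gamma_0(x,2R')$ does not fix $\xi$. It moves $B(\xi)$ off itself and moves $y$ by at most $3R'$. So $y$ is within $3R'/2$ of $\partial B(\xi)$. The nearest point $y'\in\partial B(\xi)$ lies in $P$ and is thick.
\end{proof}

\begin{lemma}\label{incidence} ${}$
\begin{enumerate}[(i)]
\item A thick point of a small plane has distance $>R$ from all other small planes. Distinct small planes are disjoint.
\item If a small plane $P$ meets $B(\xi)$, then $\xi\in\partial P$.
\item A short line meeting a small plane lies in it or is perpendicular to it.
\item A short line meeting $B(\xi)$ ends at $\xi$ or lies in a small plane.
\item The sets $P^+$ form a locally finite family of closed sets.
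\end{enumerate}
\end{lemma}

\begin{proof}
(i) The first assertion follows from (A2) and Lemma \ref{near}. Two intersecting planes share a line, and every line contains a thick point.

(ii) There is a point $y\in P\cap\partial B(\xi)$. It is thick, so by (A2) a parabolic element fixing $\xi$ preserves $P$.

(iii) Let the line $\ell$ meet $P$ at $y$, and let $\gamma\in\Gamma_0(y,4R)$ have axis $\ell$. If $\Gamma_0(y,2R')$ is non-elementary, then $\gamma$ preserves $P$. Otherwise (A1) holds and $\gamma$ fixes $\xi\in\partial P$, so $\ell\subset P$.

(iv) Let $y\in\ell\cap B(\xi)$, take $\gamma$ as before, and suppose that $\ell$ does not end at $\xi$. Then $\Gamma_0(y,6R)$ is non-elementary, so $\gamma$ preserves a small plane. If $\ell$ were not in this plane, $\gamma$ would be a rotation fixing $y$. Then $\Gamma_0(y,\mu)$ would be non-elementary, a contradiction.

(v) For horoballs and tubes this follows from discreteness. A small plane meeting a given compact set has a thick point in a fixed larger compact set. By (A2) there are finitely many such planes.
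\end{proof}

\begin{lemma}\label{hub}
Let $\cS(x)$ be the set of cells $P$ with $\dist(x,P^+)\le R$, and suppose $\cS(x)\ne\emptyset$. Then there is a cell $Q$, called a \emph{hub}, with the following properties.
\begin{enumerate}[(i)]
\item Every member of $\cS(x)$ meets $Q$.
\item Two distinct members of $\cS(x)\smallsetminus\{Q\}$ are disjoint, unless they and $Q$ are lines through one point.
\item If $P_1,P_2\in\cS(x)$ are disjoint, then $Q$ is determined by $P_1$ and $P_2$, independently of $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a cusp horoball or small plane \emph{near} if it comes within $R$ of $x$, and a short line \emph{near} if its tube does. Then $\cS(x)$ consists of the near horoballs, the near planes and the cells containing near lines. Each near line is the axis of an element of $L=\Gamma_0(x,6R)$. Each near horoball is centred at a parabolic fixed point of $L$.

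\emph{Case 1: $\Gamma_0(x,2R')$ is non-elementary and preserves a small plane $Q$.} Then all near lines and horoballs meet $Q$. By Lemma \ref{near} no other plane is near.

Outside Case 1, $L$ is elementary. Moreover, by Lemma \ref{near} every near plane then meets a near horoball.

\emph{Case 2: $L$ is elementary and contains a parabolic element, with fixed point $\xi$.} Let $Q=B(\xi)$. No other horoball is near, and all near lines end at $\xi$. All near planes meet $Q$.

\emph{Case 3: $L$ is elementary without parabolic elements.} Then only lines are near. If they all pass through one point, choose one of them, $m$, lying in a small plane if possible. Otherwise $L$ is infinite and preserves a line $m$. A near line $\ell\ne m$ is then perpendicular to $m$, and the only element of $L$ with axis $\ell$ is a half-turn. Hence $\ell$ itself comes within $R$ of $x$, and so lies in no small plane. Two such lines meet $m$ at different points, at distance $\le2R$. The product of their half-turns shows that $m$ is short. In both subcases let $Q$ be the cell containing $m$.

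This proves (i). For (ii) and (iii) we describe the members $\ne Q$ of $\cS(x)$ with Lemma \ref{incidence}.
\begin{itemize}
\item If $Q$ is a horoball, they are pairwise disjoint lines and planes through its centre. This centre is the only common ideal point of any two of them.
\item If $Q$ is a plane, they are lines perpendicular to $Q$ and horoballs centred on $\partial Q$. They are pairwise disjoint and have no common ideal points. The shortest segment between two of them lies in $Q$, by reflection in $Q$.
\item If $Q$ is a line, we are in Case 3. They are lines through one point of $Q$, or lines perpendicular to $Q$. Two disjoint ones have no common ideal point, and the shortest segment between them lies in $Q$.
\end{itemize}
Thus (ii) holds. If $P_1$ and $P_2$ have a common ideal point, then $Q$ is the cusp horoball there. Otherwise $Q$ is a line or plane containing the shortest segment between them, and at most one such cell contains a given segment.
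\end{proof}

\section{The components of the skeleton}\label{skel}

\begin{definition}
The \emph{skeleton} is the union of all cells. For a connected component $Z$ of the skeleton let $Z^+$ be the union of the $P^+$ with $P\subset Z$. Let $C(Z)$ be the closed $1$-neighbourhood of the closed convex hull of $Z^+$.
\end{definition}

\noindent
The skeleton contains all rotation axes of $\Gamma_0$. Every point of $Z^+$ is moved at most $R'$ by some element $\ne1$ of $\Gamma_0$.

\begin{theorem}\label{components}
There are absolute constants $q$ and $R_1$ such that the following holds for $R\ge R_1$ and every component $Z$ of the skeleton.
\begin{enumerate}[(i)]
\item $C(Z)$ lies within $q$ of $Z^+$, and $\dist(C(Z),C(Z'))\ge R-2q$ for $Z'\ne Z$.
\item $Z$ is contractible.
\item The stabilizer of $Z$ acts cocompactly on $\partial C(Z)$. Every element $\ne1$ of $\Gamma_0$ moves every point of $\partial C(Z)$ by more than $\mu$.
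\end{enumerate}
\end{theorem}

\begin{proof}
(i) Let $y\in P_1^+$ and $z\in P_2^+$ with $P_1\subset Z$ and $\dist(y,z)\le R$. Both cells meet the hub $Q$ of $\cS(y)$, so $P_2\subset Z$. This gives $\dist(Z^+,Z'^+)\ge R$. Moreover $y$ and $z$ are joined in $Z^+$ by five geodesic segments: one from $y$ to $P_1$, one in each of $P_1,Q,P_2$, and one to $z$. Triangles in $\HH$ are $1$-thin, so $[y,z]$ lies within $4$ of $Z^+$.

Now let $y,z\in Z^+$ be arbitrary. Join them by a sequence $(z_i)$ in $Z^+$ with steps of length $\le12$ and with as few steps as possible. If $|i-j|\le R/12$, subdivide $[z_i,z_j]$ into segments of length $\le4$ and move the subdivision points into $Z^+$. Minimality gives
\[
4(|i-j|-1)\le\dist(z_i,z_j)\le12|i-j| .
\]
So $(z_i)$ is a local quasigeodesic with absolute constants. For $R$ above an absolute bound it is at absolutely bounded Hausdorff distance from $[y,z]$ \cite[Chapter 3]{CDP}. Hence $Z^+$ is quasiconvex with an absolute constant. Every point of its convex hull lies in a tetrahedron with vertices in $Z^+$, and so within bounded distance of an edge. This proves (i). We take $R_1>2q+1$.

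(ii) Let $f\colon S^n\to Z$ be continuous, $n\ge1$. Extend it to $f\colon D^{n+1}\to C(Z)$, and triangulate $D^{n+1}$ so that the images of simplices have diameter $\le1$. For a simplex $\sigma$ let $\mathcal T(\sigma)$ be the set of cells $P$ with $\dist(f(\sigma),P^+)\le q$. It is non-empty by (i), and lies in $\cS(x)$ for $x\in f(\sigma)$. Let $K(\sigma)$ be the union of these cells, together with the hub if two of them are disjoint.

By Lemma \ref{hub}(iii), $\sigma'\subset\sigma$ implies $K(\sigma')\subset K(\sigma)$. Each $K(\sigma)$ is contractible. Indeed, if the hub $Q$ is among its cells, retract each of the others onto its convex intersection with $Q$. Otherwise $K(\sigma)$ is one cell or a union of lines through a point, by Lemma \ref{hub}(ii). For $\sigma\subset S^n$ we have $f(\sigma)\subset K(\sigma)$. By induction over the simplices, $f|_{S^n}$ extends to a map sending every $\sigma$ into $K(\sigma)$. Its image is connected, so it lies in $Z$. Since $Z$ is triangulable, it is contractible.

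(iii) A point moved at most $\mu$ by some $\gamma\ne1$ lies in a cusp horoball, in a tube, or within $\mu/2$ of the axis of a half-turn. So it lies in the interior of some $C(Z')$. The union of the sets $\partial C(Z)$ is closed and invariant and avoids the cusp horoballs, so it is $\Gamma_0$-cocompact. With (i), both assertions follow.
\end{proof}

\section{Exchanging a convex set with a wide collar}\label{glue}

Let $A$ be a discrete group, and let $C\subset\HH$ be a non-empty closed convex $A$-invariant set. Assume:
\begin{equation}\label{collar}
A\bs\partial C\text{ is compact, and }\dist(y,\gamma y)>\mu\text{ for }y\in\partial C,\ 1\ne\gamma\in A .
\end{equation}
Then $A$ acts freely outside $C$. Let $\Omega\subset\partial\HH$ be the complement of the ideal boundary of $C$, and let $S=A\bs\Omega$. In this section ``bounded'' means bounded by an absolute constant.

We write conformal metrics as length elements. In the upper half-space model, the visual metric from $x=(w,y)$ is
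\[
\nu_x=\frac{2y\,|dz|}{|z-w|^2+y^2},\qquad\text{and}\qquad |\log(\nu_x/\nu_{x'})|\le\dist(x,x').
\]
For $\xi\in\Omega$ let $h_C(\xi)=\max_{x\in C}\nu_x(\xi)$. The maximum is attained at a unique point $\pi(\xi)\in\partial C$. A \emph{normalized chart} at $\xi$ is a M\"obius coordinate $z$ with $\xi=0$ and $\pi(\xi)=(0,1)$.

\begin{lemma}\label{metric}
$S$ is a compact Riemann surface. There are an absolute $\rho>0$ and a smooth conformal metric $h$ on $S$ with the following properties. The ratio $h/h_C$ and its inverse are bounded. In every normalized chart the disc $|z|\le\rho$ embeds in $S$, and on it $h=e^u|dz|$ with $u$ bounded in $C^4$.
\end{lemma}

\begin{proof}
In a normalized chart $C$ lies outside the open unit half-ball, by convexity. Hence $\Omega$ contains the unit disc, and
\[
|dz|\le h_C\le4|dz|\qquad\text{for }|z|\le1/2 .
\]
The point $\pi(z)$ lies outside that half-ball and inside the horoball at $z$ through $(0,1)$. This region shrinks to $(0,1)$ as $z\to0$. So there is an absolute $r\le1/2$ with $\dist(\pi(z),\pi(0))\le\mu/2$ for $|z|<r$. By \eqref{collar} the disc $|z|<r$ is disjoint from its translates. As $\pi$ is proper, $S$ is compact.

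Let $\rho=r/50$. Choose a maximal $\rho$-separated set $\{p_i\}$ in $(S,h_C)$, with normalized charts $z_i$. Fix a smooth $\chi\ge0$ that is positive on $|z|\le\rho$ and supported in $|z|<2\rho$. Put $h^2=\sum_i\chi(z_i)|dz_i|^2$. Every point is within $\rho$ of some $p_i$, so $h_C/h$ is bounded. Suppose the $i$-th term is non-zero somewhere on the disc $|z|\le\rho$ of a normalized chart. Then $p_i$ is within $12\rho$ of its centre, so the number of such $i$ is bounded. Also $z_i$ is holomorphic and bounded on $|z|\le5\rho$. The Cauchy estimates give the remaining bounds.
\end{proof}

We recall Epstein's construction \cite{Ep,BB}. Let $N$ be a complete hyperbolic orbifold whose conformal boundary $S$ is compact and without cone points. Let $h$ be a smooth conformal metric on $S$, with $h=e^u|dz|$ in a M\"obius coordinate. The formula
\begin{equation}\label{epstein}
\Ep(z,\tau)=\Bigl(z+\frac{4u_{\bar z}}{e^{2u+2\tau}+4|u_z|^2},\ \frac{2e^{u+\tau}}{e^{2u+2\tau}+4|u_z|^2}\Bigr)
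\end{equation}
gives the point whose visual metric agrees with $e^\tau h$ to first order at $z$. It defines a map $\Ep\colon S\times\RR\to N$. The pulled back metric is
\begin{equation}\label{pullback}
d\tau^2+\tfrac14e^{2\tau}h^2\bigl((1+e^{-2\tau}\Theta)\,\cdot\,,(1+e^{-2\tau}\Theta)\,\cdot\,\bigr).
\end{equation}
Here $\Theta$ is a self-adjoint endomorphism of $TS$. Its entries are $e^{-2u}$ times universal polynomials in the first and second derivatives of $u$.

\begin{lemma}\label{embed}
Suppose that $\|\Theta\|<e^{2\tau_0}$ everywhere and that $\Ep(S\times[\tau_0,\infty))$ avoids the singular locus. Then $\Ep$, extended by the identity at $\tau=\infty$, embeds $S\times[\tau_0,\infty]$ as a collar of $S$ in $N\cup S$.
\end{lemma}

\begin{proof}
By \eqref{pullback}, $\Ep$ is a local diffeomorphism for $\tau\ge\tau_0$, and the level surfaces are strictly convex. By \eqref{epstein} it is also a local diffeomorphism at $e^{-\tau}=0$. So it is injective near $\tau=\infty$.

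Let $\tau_1\ge\tau_0$ be minimal such that $\Ep$ is injective for $\tau>\tau_1$. Suppose two distinct points with $\tau\ge\tau_1$ have the same image. Since $\Ep$ is open, both have $\tau=\tau_1$, and their outer sides $\tau>\tau_1$ are disjoint. So the two sheets are tangent with opposite normals. By strict convexity both outer sides then contain a punctured disc of the common tangent plane, a contradiction. Thus $\Ep$ is injective on the compact set $S\times[\tau_1,\infty]$. If $\tau_1>\tau_0$, it would be injective on a neighbourhood of this set. Hence $\tau_1=\tau_0$.
\end{proof}

\begin{theorem}\label{exchange}
For every $\eta\in(0,1)$ there is an $s>0$ with the following property. Let $A$ and $C$ satisfy \eqref{collar}. Then there is a contractible $A$-invariant closed domain $X\subset\HH$ with smooth boundary such that:
\begin{enumerate}[(i)]
\item $C$ lies in the interior of $X$, and $X$ lies within $s$ of $C$.
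\item Let $(W,T)$ be a finite disjoint union of admissible pairs, with $\partial W\smallsetminus T$ identified with $A\bs\partial X$. Then $W\smallsetminus T$ has a complete metric of finite volume, with curvature in $[-1-\eta,-1+\eta]$ and hyperbolic cusps at $T$, for which the identification extends to an isometry of collars with $A\bs X$.
\end{enumerate}
\end{theorem}

\begin{proof}
If $C=\HH$, take $X=\HH$ and use (F5). Otherwise take $h$ from Lemma \ref{metric} and form $\Ep$ for $N=A\bs\HH$. In normalized charts $\Theta$ is bounded in $C^2$. There is an absolute $c$ with
\begin{equation}\label{position}
|\dist(\Ep(\xi,\tau),C)-\tau|\le c\qquad\text{for }\tau\ge0 .
\end{equation}
For the lower bound, the visual metric from $\Ep(\xi,\tau)$ at $\xi$ is $e^\tau h(\xi)$, while that from any point of $C$ is at most $h_C(\xi)$. For the upper bound, \eqref{epstein} shows that $\Ep(0,\tau)$ has bounded distance from $(0,e^{-\tau})$ in a normalized chart.

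Let $\tau_0$ be large in terms of $\eta$, and put $X=\HH\smallsetminus\Ep(\Omega\times(\tau_0+2,\infty))$. By \eqref{position}, $C$ lies in the interior of $X$, and Lemma \ref{embed} applies. So $X$ is a deformation retract of $\HH$, and $A\bs\partial X$ is identified with $S$. Let $s=\tau_0+2+c$. If $\dist(x,C)>s$, then the ray from $x$ pointing away from $C$ ends in $\Omega$ and does not meet $\partial X$. Hence $x\notin X$. This proves (i).

By (F5) the interior of $W$ has a geometrically finite structure $N'$ with conformal boundary $S$. Form $\Ep'$ and $\Theta'$ for $N'$ with the same metric $h$. The disc $|z|\le\rho$ of a normalized chart is embedded in $S$. So it lifts injectively to the domain of discontinuity of $N'$, and a M\"obius coordinate for $N'$ is a univalent function $f(z)$ on it. We may take $f$ holomorphic with $f(0)=0$ and $f'(0)=1$. By Koebe's distortion theorem, $f$ and $\log|f'|$ are bounded in $C^4$ on $|z|\le\rho/2$. In the coordinate $f$, the function $u$ is replaced by $u-\log|f'|$. Therefore $\Theta'$ is also bounded in $C^2$, independently of $W$.

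By Lemma \ref{embed} we can identify $W\smallsetminus T$ with $N'\smallsetminus\Ep'(S\times(\tau_0+2,\infty))$. Fix a smooth $\phi\colon\RR\to[0,1]$ that is $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. On $S\times[\tau_0,\tau_0+2]$ use the metric \eqref{pullback} with the endomorphism $\Theta'+\phi(\tau-\tau_0)(\Theta-\Theta')$. Elsewhere keep the metric of $N'$. Near the boundary this is the metric of $A\bs X$.

At the centre of a normalized chart use the coordinates $\zeta=e^{\tau_0+u(0)}z$ and $\tau'=\tau-\tau_0\in[0,2]$. The $2$-jet of the new metric differs by $O(e^{-\tau_0})$ from that of the hyperbolic metric $d\tau'^2+\frac14e^{2\tau'}|d\zeta|^2$, with an absolute constant. So the curvature is within $\eta$ of $-1$.
\end{proof}

\section{The decomposition of the underlying space}\label{dec}

\begin{theorem}\label{main}
For every $\varepsilon>0$ there is a $V$ with the following property. Let $\Gamma$ be a lattice contained in a congruence lattice of covolume $\ge V$. Then:
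\begin{enumerate}[(i)]
\item The surfaces of low genus are finite in number, embedded and disjoint.
\item The interior of $M'(\Gamma)$ has a complete hyperbolic metric of finite volume.
\item $(1-\varepsilon)\vol(\Gamma)\le\Vol(M'(\Gamma))=\Vol(M(\Gamma))\le\vol(\Gamma)$.
\item If $\Gamma$ is itself a congruence lattice, then $M'(\Gamma)$ is connected.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose $\eta\in(0,1)$ with $(1-\eta)^{5/2}\ge1-\varepsilon$, and take $s$ from Theorem \ref{exchange}. Choose $R>\max(R_0,R_1,2q+2s,13)$, and then $R'$ as in Section \ref{incid}. Finally choose $V$ so that every congruence lattice $\Gamma_0$ of covolume $\ge V$ satisfies \eqref{good}, and has $\Gamma_0(x,2R')\ne1$ on a proportion $\le\eta$ of its quotient (Corollary \ref{thin}). Let $\Gamma\subset\Gamma_0$. All cells are those of $\Gamma_0$.

\medskip\noindent
(a) \emph{The surfaces.} The small planes are disjoint and locally finite, and each contains a thick point. So they project to finitely many disjoint embedded surfaces $\Sigma=\Gamma_P\bs P$ in $\Gamma\bs\HH$. By Corollary \ref{lowgenus} and \eqref{good}, these include all surfaces of low genus. This proves (i).

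We truncate each cusp at depth $1$ inside its cusp horoball. The surfaces $\Sigma$ meet each boundary torus in disjoint closed Euclidean geodesics, which are parallel and essential. In forming $\overline M(\Gamma)$ we close up the boundary circles of all the $\Sigma$ by disjoint discs in the added balls and solid tori. A surface $\Sigma\notin\cF$ then has negative Euler characteristic, or it has a free boundary coming from the axis of a half-turn in its plane.

No member of $\cF$ is a disc. So $\cF$ consists of spheres, projective planes, tori, Klein bottles, annuli and M\"obius bands, and $T:=\partial M'(\Gamma)$ consists of tori. A component of $T$ meeting a surface $\Sigma\notin\cF$ is either a cusp torus or a cyclic union of annuli, and in the second case $\Sigma$ meets it in core curves of these annuli. In both cases the curves of $\Sigma\cap T$ are essential in $T$.

\medskip\noindent
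(b) \emph{A neighbourhood of the skeleton.} For each component $Z$ of the skeleton, apply Theorem \ref{exchange} to $C(Z)$ and the stabilizer of $Z$ in $\Gamma$. This is allowed by Theorem \ref{components}(iii). Choose the domains $X(Z)$ equivariantly. They are disjoint because $R>2q+2s$. Let $E$ be the closure of the complement of their image in $\Gamma\bs\HH$. It is a compact hyperbolic manifold with boundary, and it is not affected by the passage to $M'(\Gamma)$. Write $M'(\Gamma)=E\cup W$, with $\partial W=\partial E\sqcup T$. Let $Y\subset W$ be the space obtained from the image of the skeleton by the same truncating, filling, cutting and capping.

We claim that $Y\hookrightarrow W$ is a homotopy equivalence. Cut $\HH$ along the planes over $\cF$, and let $H'$ be one of the resulting closed convex regions. Let $U$ be $Z$ or $X(Z)$, and suppose that $U$ meets $H'$. The connected set $U$ contains every small plane that it meets. So a point of $U\smallsetminus H'$ lies behind a boundary plane of $H'$ that is contained in $U$, and hence in $Z$. Thus nearest point projection to $H'$ retracts $U$ onto $U\cap H'$, and $Z$ meets $H'$ whenever $X(Z)$ does.

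It follows that $Z\cap H'$ and $X(Z)\cap H'$ are both empty or both contractible. Their stabilizer acts freely off $Z$. So the first is an equivariant deformation retract of the second, and we get a homotopy equivalence of the quotients cut along $\cF$. Truncating the cusps changes neither homotopy type. Filling and capping attach the same spaces along the same subsets of both. This proves the claim.

\medskip\noindent
(c) \emph{The components of $(W,T)$ are admissible.} The space $Y$ consists of $T$, the balls added in the last capping, the surfaces $\Sigma\notin\cF$, a finite graph coming from the lines, and the blocks coming from the cusp horoballs. By Lemma \ref{incidence} the graph meets the rest in finitely many points. We simplify $Y$ without changing its homotopy type.
\begin{itemize}
\item A block at a capped or filled cusp is a ball or a solid torus. It meets the other parts in disjoint contractible sets. So it can be replaced by a graph.
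\item A block at any other cusp is a product $T_0\times[0,1]$, where $T_0\subset T$ is a torus or an annulus. It collapses onto its intersection with $T$ and the surfaces, together with finitely many arcs.
\item A surface with free boundary collapses onto its circles in $T$ together with a graph. The remaining balls can be contracted to points.
\end{itemize}
We are left with a finite graph of spaces. The vertex spaces are the tori of $T$, compact surfaces of negative Euler characteristic, and points. The edge spaces are points and circles. Each circle identifies one boundary component of a surface with an essential curve in a torus. All these spaces are aspherical and all edge maps are $\pi_1$-injective. So the components of $W$ are aspherical. They have the homotopy type of 2-complexes, so none is closed. The tori of $T$ are $\pi_1$-injective.

Consider the Bass--Serre tree of a component. The boundary subgroups of a surface of negative Euler characteristic form a malnormal family. So an element $\ne1$ can fix two adjacent edges only if their common vertex is a torus vertex, and it fixes no edge joining two torus vertices. Hence it fixes at most one torus vertex, and no path of length $3$. The first fact says that the torus groups form a malnormal family. The second shows that a subgroup $\ZZ^2$ preserves no line of the tree, since its action on a line has a kernel. So it fixes a vertex, which must be a torus vertex.

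\medskip\noindent
(d) \emph{The metric.} By Theorem \ref{exchange}(ii), the metric of $E$ extends to a complete metric $g$ of finite volume on the interior of $M'(\Gamma)$, with curvature in $[-1-\eta,-1+\eta]$ and hyperbolic cusps. So each component is aspherical and atoroidal, and is not Seifert fibred. Geometrization gives (ii).

A point $x\in X(Z)$ is within $q+s<R/2$ of $Z^+$, so $\Gamma_0(x,2R')\ne1$. Hence $\vol(E)\ge(1-\eta)\vol(\Gamma)$. By (F6) applied to $(1-\eta)g$,
\[
\Vol(M'(\Gamma))\ge(1-\eta)^{3/2}\vol(E)\ge(1-\varepsilon)\vol(\Gamma).
\]

\noindent
(e) \emph{The pieces.} Cut $\overline M(\Gamma)$ only along the spheres and projective planes of $\cF$, and cap. Let $N_1,\dots,N_n$ be the components. In them, take regular neighbourhoods of the Klein bottles of $\cF$. Also take a regular neighbourhood of the union of the annuli, the M\"obius bands and the boundary tori that they meet. All these neighbourhoods are foliated by circles. None is a solid torus, because those of the second kind have at least two boundary components. So they are Seifert manifolds with incompressible boundary.

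Their complement, cut along the tori of $\cF$, is $M'(\Gamma)$. By (ii), each $N_i$ is therefore irreducible with incompressible boundary, and the hyperbolic pieces of the $N_i$ are the components of $M'(\Gamma)$. Every $N_i$ contains at least one of them.

If a disc compresses a boundary torus of a manifold, then the manifold has a summand $S^1\times D^2$, and filling along the boundary of the disc turns this summand into $S^1\times S^2$. So $M(\Gamma)$ and $\overline M(\Gamma)$ have the same hyperbolic pieces. With (d) and (F7) this proves (iii).

\medskip\noindent
(f) \emph{Connectedness.} Let $\Gamma$ be a congruence lattice. Since $M'(\Gamma)$ does not depend on $\Gamma_0$, we may take $\Gamma_0=\Gamma$. Suppose that cutting $\Gamma\bs\HH$ along $\cF$ disconnects it. Let $O$ be a component, and let $\alpha>0$ be the area of its boundary. Put $f=\min(1,\dist(\cdot,\partial O))$ on $O$ and $f=0$ elsewhere. Then
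\[
\int|\nabla f|^2\le\alpha\int_0^1\cosh^2\tau\,d\tau\le2\alpha .
\]
Enlarging the cusp horoballs by distance $1$ keeps them disjoint and multiplies the area of each cusp of $\partial O$ by $e$. So the thick points of $\partial O$ have area $\ge\alpha/2$. By Lemma \ref{incidence}(i), the normal segments of length $R/2$ from these points are disjoint and realize the distance to $\partial O$. Hence $\int f^2\ge\frac\alpha2(\frac R2-1)$, and the Rayleigh quotient of $f$ is at most $8/(R-2)<3/4$.

Two components give two such functions with disjoint supports up to measure zero. A linear combination of them is orthogonal to the constants, which contradicts (F4). This proves (iv).
\end{proof}

\begin{corollary}\label{decomp}
Let $\Gamma$ be as in Theorem \ref{main}. Let $a$ and $b$ be the numbers of spheres and of projective planes in $\cF$, and let $c$ be the number of Dehn fillings used to form $\overline M(\Gamma)$. Then:
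\begin{enumerate}[(i)]
\item The prime decomposition of $M(\Gamma)$ is
\[
N_1\#\cdots\#N_n\ \#\ b\,\RR P^3\ \#\ c\,(S^1\times D^2)\ \#\ (a-n+1-c)(S^1\times S^2).
\]
Each $N_i$ has a hyperbolic piece. If $\Gamma$ is a congruence lattice, then $n=1$ and there is exactly one hyperbolic piece.
\item The hyperbolic pieces of the $N_i$ are the components of $M'(\Gamma)$. The Seifert pieces are the regular neighbourhoods of the Klein bottles of $\cF$, and of the components of the union of its annuli and M\"obius bands with the boundary tori that they meet.
\end{enumerate}
\end{corollary}

\begin{proof}
This follows from part (e) of the preceding proof, from Theorem \ref{main}(iv), and from the uniqueness of the prime decomposition.
\end{proof}

\noindent
\emph{Remark}: By Theorem \ref{main}(iii) and \cite{Bo}, for each $v$ only finitely many conjugacy classes of congruence lattices have $\Vol(M(\Gamma))\le v$. The arithmetic lattices with this property lie in finitely many commensurability classes.

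\section{The orbit spaces of the Bianchi groups}

Let $d\in\mathbb N$ be squarefree, and let $k=\QQ(i\sqrt d)$, $\fo$, $D$ and $t$ be as in the introduction. We use the notation of \cite{Kr}. For an order $\fG$, let $P\Gamma(\fG)$ be its norm one group modulo $\pm1$. For a maximal order $\fN\subset M_2(k)$ let $\lambda(\fN)=[\fN:\fN\cap M_2(\fo)]$.

Let $\fG$ be an order in an indefinite $\QQ$-quaternion algebra $F$, with reduced discriminant $\Delta(\fG)>0$. Let $\left(\frac Fp\right)$ be $1$ or $-1$ according as $F$ splits or ramifies at $p$. The order $\fG$ is \emph{$\fo$-compatible} if $\fo_p$ embeds in $\fG_p$ whenever $\fG_p$ is not maximal. For $F\subset M_2(k)$, Kr\"amer proves the following.
\begin{enumerate}[(K1)]
\item The orders $F\cap\fN$ are exactly the $\fo$-compatible orders of $F$ \cite[Satz 5.6]{Kr}.
\item If $\fG=F\cap\fN$, then
\begin{equation}\label{hilbert}
\left(\frac{\Delta(\fG)\lambda(\fN),-d}{p}\right)=\left(\frac Fp\right)\quad\text{for all places }p .
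\end{equation}
The Hilbert symbols of $(\lambda(\fN),-d)$ determine the isomorphism type of $\fN$ \cite[Korollar 5.10, Lemma 5.5]{Kr}.
\item If $\fG=F\cap\fN$, then the optimal embeddings $\fG\hookrightarrow\fN$ form $2^tC(\fG)$ classes under $P\Gamma(\fN)$. Here $C(\fG)$ is the number of maximal orders of $M_2(k)$ that meet $F$ in $\fG$. It is an explicit product of local factors, bounded in terms of $\fG$ \cite[Satz 4.9, Lemma 7.2, Satz 7.3]{Kr}.
\end{enumerate}

\begin{definition}
Let $\mathcal G$ be the set of isomorphism classes of orders $\fG$ in indefinite $\QQ$-quaternion algebras for which the curve $\Sigma(\fG)=P\Gamma(\fG)\bs\HH^2$ has genus $\le1$.
\end{definition}

\noindent
The set $\mathcal G$ is finite. Indeed, by (F4) there are finitely many groups $P\Gamma(\fG)$. Each spans an order, and an order lies in only finitely many others.

\begin{theorem}\label{bianchi}
Let $d$ be sufficiently large, let $\fN\subset M_2(k)$ be a maximal order, and let $\Gamma=P\Gamma(\fN)$. Then:
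\begin{enumerate}[(i)]
\item The surfaces of low genus are disjoint two-sided copies of the curves $\Sigma(\fG)$ with $\fG\in\mathcal G$. The number of those belonging to $\fG$ is
\[
\frac{2^t\,C(\fG)}{[\Aut(\fG):P\Gamma(\fG)]}
\]
if $\fG$ is $\fo$-compatible and satisfies \eqref{hilbert}, and $0$ otherwise.
\item $M(\Gamma)\cong N\ \#\ c\,(S^1\times D^2)\ \#\ (a-c)(S^1\times S^2)$ with $a\ll2^t$. The manifold $N$ is irreducible and has exactly one hyperbolic piece. Its volume is $(1+o(1))|D|^{3/2}\zeta_k(2)/4\pi^2$ as $d\to\infty$.
\item For $\Gamma=PSL_2(\fo)$ we have $c\ge1$ and $a\ge2^{t-1}$.
\item For all but at most $|\mathcal G|$ isomorphism types of $\fN$, the space $\Gamma\bs\HH$ is homeomorphic to a hyperbolic manifold of finite volume.
\end{enumerate}
\end{theorem}

\begin{proof}
We have $\vol(\Gamma)=|D|^{3/2}\zeta_k(2)/4\pi^2$ \cite[Chapter 11]{MR}. So Theorem \ref{main} applies for large $d$.

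(i) The planes $P$ whose stabilizer has finite coarea correspond to the indefinite $\QQ$-quaternion algebras $F\subset M_2(k)$. Here $F$ is spanned by the elements of $\Gamma_P$ that preserve the sides of $P$, and $F\otimes\RR$ is the conjugate of $M_2(\RR)$ belonging to $P$. Since $M_2(k)=F\oplus i\sqrt d\,F$, these elements form the group $P\Gamma(\fG)$ with $\fG=F\cap\fN$. For a surface of low genus, $\fG\in\mathcal G$.

An element of $\Gamma_P$ exchanging the sides of $P$ has the form $i\sqrt d\,\beta$, with $\beta\in F$ of norm $-1/d$. The element $\beta$ normalizes $\fG$. For $p\nmid\Delta(\fG)$ the normalizer of $\fG_p\cong M_2(\ZZ_p)$ has norms of even valuation only. Hence $d\mid\Delta(\fG)$. For $\fG\in\mathcal G$ and large $d$ this is impossible, so $\Gamma_P=P\Gamma(\fG)$. Thus the surfaces of low genus correspond to the $\Gamma$-classes of algebras $F$ with $F\cap\fN\in\mathcal G$.

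By (K1) and (K2) the stated conditions on $\fG$ are necessary. Conversely, suppose they hold. By \eqref{hilbert}, the algebra $F$ of $\fG$ splits at every prime that splits in $k$, so it embeds in $M_2(k)$. By (K1), $\fG=F\cap\fN'$ for a maximal order $\fN'$, and $\fN'\cong\fN$ by (K2). So $\fG$ embeds optimally in $\fN$.

The group $\Aut(\fG)$ acts on the $\Gamma$-classes of optimal embeddings. Its orbits correspond to the $\Gamma$-classes of their images, and every stabilizer is $\Gamma_P=P\Gamma(\fG)$. The formula now follows from (K3).

(ii) follows from (i), Theorem \ref{main} and Corollary \ref{decomp}, with $b=0$ and $n=1$.

(iii) For $\fG=M_2(\ZZ)$ and $\fN=M_2(\fo)$ we have $C(\fG)=1$ and $\Aut(\fG)=PGL_2(\ZZ)$. So there are $2^{t-1}$ copies of the modular curve. Each is a disc in $M(\Gamma)$, and hence a sphere in $\overline M(\Gamma)$.

(iv) By (K2), each $\fG\in\mathcal G$ occurs for at most one type of $\fN$. For the other types there are no surfaces of low genus, so $M(\Gamma)=M'(\Gamma)$. All cusps are toral since $d\ne1,3$, so $\Gamma\bs\HH$ is the interior of $M(\Gamma)$.
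\end{proof}

\end{document}
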